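\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\Pn}{\mathsf{P}_n}
\newcommand{\Risk}{\mathsf{R}}
\newcommand{\MI}{\mathsf{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{\mathsf{Var}}

\title{Root-$n$ and efficient estimation of one regression coefficient
from a data stream: sharp memory thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Regression adjustment is the standard way to estimate the effect of an
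exposure in the presence of $p$ covariates. When the data arrive in a
stream, it has not been known how much memory this requires: existing
efficient estimators store all the nuisance coefficients to high
precision, although the target is a single number. We answer the question
for one-pass estimators with $M$ bits of memory, an unknown
well-conditioned design, and $n^\eta\le p\le n^{1-\eta}$. Root-$n$
estimation is possible if and only if $M/p$ is bounded away from zero, and
efficient estimation is possible if and only if $M/p\to\infty$. Neither
condition involves a logarithm. For randomized experiments with Gaussian
covariates we find the exact efficiency bound: with $c$ bits per covariate,
a fraction $4^{-c}$ of the variance explained by the covariates cannot be
adjusted away. Our estimator applies a doubly robust expansion recursively
over nested blocks of coordinates. It attains the root-$n$ rate without
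ever holding a consistent estimate of the nuisance parameter.
\end{abstract}

\section{Introduction}

In many experiments and observational studies, the effect of an exposure
$A$ on an outcome $Y$ is summarized by the coefficient $\theta$ of $A$ in
the linear projection of $Y$ on $A$ and a vector $X$ of $p$ covariates.
The coefficients of $X$ are nuisance parameters. When observations arrive
in a stream and cannot be revisited, the estimate must be computed from a
summary that is updated as the data go by. Least squares keeps of the order
of $p^2$ numbers. Averaged stochastic gradient descent \citep{polyak} keeps
of the order of $p$, and stochastic gradient methods now underlie much of
online inference \citep[e.g.,][]{chen,han}. Two gaps in the theory leave it
unclear how small the summary can be.

First, these methods keep an increasingly accurate estimate of the whole
nuisance vector. At the usual precision of $O(\log n)$ bits per number this
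takes $O(p\log n)$ bits. Doubly robust estimators \citep{rrz,dml} tolerate
larger nuisance errors, but their standard analysis still asks for errors
that are polynomially small in $n$, and so for memory of the same order.

Second, the available lower bounds for regression concern recovery of the
entire coefficient vector \citep{sd,ssv,dks,openai}. The same is true of
results on streaming estimation of means and regression functions
\citep{wu,quan}; see \citet{berg} for a survey. These bounds do not apply
to one coefficient, which can be written down to root-$n$ accuracy in
$O(\log n)$ bits. Bounds for detecting a signal against a simple null
\citep[e.g.,][]{detect} do not address the asymptotic variance once the
signal is easy to detect. The closest result that we know is for the
entropy of a distribution on $k$ symbols, where accuracy $\epsilon$ with
$M$ bits requires of the order of $k/(M\epsilon^2)$ observations
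\citep{entropy}. To our knowledge, the memory needed for a regression
coefficient has only been located between $\log n$ and $p\log n$ bits.

In this paper we close this gap, with the following results. First, for
every $c>0$ we construct a root-$n$ consistent estimator that uses $cp$
bits, and we show that it becomes efficient when $c\to\infty$, however
slowly. Second, we show that $M\ll p$ bits inflate the variance by a factor
of order $p/M$ when the second moments of the covariates are known, and of
order at least $(p/M)^2$ when they are not. The lower bounds persist for
arbitrarily large samples. Third, we obtain the exact asymptotic minimax
risk with $cp$ bits in a randomized experiment. It exceeds the classical
efficiency bound for every finite $c$.

Our estimator builds on expansions with a product remainder
\citep{rrz,dml}, their recursive use in sequentially doubly robust
estimation \citep{luedtke}, and multilevel allocation of observations
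\citep{giles}. We combine these with polynomial approximation of an inverse
covariance matrix \citep[as in][]{kong} and with the space-saving recursion
of \citet{savitch}. Our lower bounds draw on the study of Fisher
information after quantization \citep{barnes} and on the multiscale
argument of \citet{bgw} for the coin problem. A discrete counterpart of our
device of splitting each observation and revealing the nuisance parameter
after the pass appears in \citet{entropy}.

\section{Notation and statement of the problem}

We observe independent copies $Z_1,\ldots,Z_n$ of
$Z=(X,A,Y)\in\R^q$, where $q=p+2$ and $Z\sim\P$. We write $\Pn$ for the
empirical average, $\|\cdot\|$ for the Euclidean or operator norm, and
$\MI$ for mutual information in nats. Let $\Sigma=\E ZZ^\top$ and
$\Theta=\Sigma^{-1}$. An intercept may be included in $X$.

\begin{assumption}[Conditioning and moments]\label{ass:mom}
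For a known constant $\kappa\ge16$, the eigenvalues of $\Sigma$ lie in
$[1/\kappa,\kappa]$, and $\E(u^\top Z)^8\le\kappa^4$ for all unit vectors
$u$.
\end{assumption}

\begin{assumption}[Dimension]\label{ass:dim}
For a constant $\eta>0$, we have $n^\eta\le p\le n^{1-\eta}$ as
$n\to\infty$.
\end{assumption}

Let $\cP$ contain all distributions satisfying Assumption~\ref{ass:mom},
and let $\cP^{\rm iso}$ contain those for which also $\E XX^\top=I$. The
letter $C$ denotes positive constants that do not depend on $n$, $p$, $M$
or $\P$.

The target $\theta$ is the coefficient of $A$ in the $L_2(\P)$ projection
of $Y$ on the linear functions of $(X,A)$. We do not assume that the
regression is linear. Let $\varepsilon$ be the residual of this projection
and $\xi$ the residual of the projection of $A$ on $X$. The efficient
influence function in the nonparametric model \citep{bkrw} and its variance
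are
\[
\varphi(Z)=\xi\varepsilon/\E\xi^2,\qquad v(\P)=\E\varphi^2 .
\]

\begin{definition}[One-pass estimator]
An estimator with $M$ bits of memory has states $S_i\in\{0,1\}^M$, starts
from a fixed $S_0$, updates $S_i=F_i(S_{i-1},Z_i)$, and returns
$\hat\theta=F(S_n)$. The maps are measurable and otherwise arbitrary. They
may depend on a random seed that is independent of the data and is not
charged to the memory.
\end{definition}

As usual in this literature, only what is carried from one observation to
the next is counted. For a model $\mathcal M$, define the scaled minimax
risk
\[
\Risk_{n,M}(\mathcal M)=\inf_{\hat\theta}\sup_{\P\in\mathcal M}
n\,\E(\hat\theta-\theta)^2,
\]
where the infimum is over estimators with $M$ bits. We call a sequence of
estimators \emph{efficient} if
$\limsup_n\sup_{\P\in\cP}\{n\,\E(\hat\theta-\theta)^2-v(\P)\}\le0$. Our
main result is the following. All proofs are in the Supplementary Material.

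\begin{theorem}[Memory thresholds]\label{thm:main}
Let Assumption~\ref{ass:dim} hold and let $M=M_n$.
\begin{enumerate}[(i)]
\item $\Risk_{n,M}(\cP)=O(1)$ if and only if $\liminf M/p>0$.
\item An efficient sequence of estimators with $M$ bits exists if and only
if $M/p\to\infty$.
\end{enumerate}
\end{theorem}

\section{Doubly robust estimation with rounded nuisance parameters}

We first describe a simple estimator and the obstacle that it meets. Since
$\theta=-\Theta_{AY}/\Theta_{YY}$, it suffices to estimate quantities of
the form $u^\top\Theta u'$. Let $x$ and $x'$ approximate $\Theta u$ and
$\Theta u'$, and define the residuals $r=u-\Sigma x$ and $r'=u'-\Sigma x'$.
Multiplying out gives
\begin{equation}\label{eq:dr}
u^\top\Theta u'=x^\top u'+u^\top x'-\E\{(x^\top Z)(x'^\top Z)\}
+r^\top\Theta r'.
\end{equation}
Once $x$ and $x'$ are stored, one running sum estimates the expectation in
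\eqref{eq:dr}. The doubly robust estimator does this and drops the last
term, which is justified when $\|r\|\,\|r'\|=o(n^{-1/2})$.

With a bounded number of bits per coordinate, the residuals do not even
tend to zero, so the last term must be estimated. One could go through the
coordinates in groups of $p/\log n$, keeping precise running sums for one
group at a time. Each group would then receive only a fraction $1/\log n$
of the sample, and the root-$n$ rate would be lost. Section~\ref{sec:est}
avoids this loss by applying an expansion like \eqref{eq:dr} to its own
remainder.

\section{Efficiency theory under a memory constraint}\label{sec:eff}

We now turn to what no estimator can do. Our first bound is nonasymptotic
and uses only Gaussian distributions.

\begin{theorem}[Variance inflation]\label{thm:lower}
There is an absolute constant $c_0>0$ such that, for all $n\ge1$, $p\ge2$
and $M\ge1$,
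\[
\text{\rm(a)}\ \ \Risk_{n,M}(\cP^{\rm iso})\ge
c_0\min\Big\{\frac pM,\sqrt n\Big\},\qquad
\text{\rm(b)}\ \ \Risk_{n,M}(\cP)\ge
c_0\min\Big\{\frac{p^2}{M^2},\sqrt n\Big\}.
\]
\end{theorem}

In the submodel used for (a), the information about $\theta$ lies along an
unknown direction in covariate space. That direction is easy to learn, but
$M$ bits retain only a fraction of order $M/p$ of it. In (b) the
information lies in the covariance between two unknown directions, and the
loss occurs twice. Proposition~\ref{prop:iso} below shows that (a) has the
right order.

Theorem~\ref{thm:lower} does not exclude efficiency with, say, $100p$ bits.
To settle this we study a randomized experiment. Let $\cP^{\rm rand}_r$
consist of the distributions with
\[
Y=\theta A+\gamma^\top X+\varepsilon,\qquad |\theta|\le1,\quad
\|\gamma\|\le r,
\]
where $X\sim N(0,I_p)$, $\varepsilon\sim N(0,1)$, and the uniform sign $A$
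are independent. Here $v(\P)=1$, and the unadjusted estimator $\Pn(AY)$ has
worst-case scaled risk $1+r^2$. For $r=1$ the eigenvalues of $\Sigma$ lie
in $[2-\sqrt3,2+\sqrt3]$ and $\E(u^\top Z)^8\le105(2+\sqrt3)^4$, so
$\cP^{\rm rand}_1\subset\cP^{\rm iso}$.

\begin{theorem}[Efficiency bound with $c$ bits per covariate]
\label{thm:exact}
Let Assumption~\ref{ass:dim} hold, fix $r>0$, and let
$M/p\to c\in(0,\infty)$. Then
\[
\Risk_{n,M}(\cP^{\rm rand}_r)\longrightarrow 1+r^2\,4^{-c}.
\]
\end{theorem}

The quantity $r^24^{-c}$ is the squared error of the best $cp$-bit
description of $\gamma$; see \citet{zhu} for its role when the vector
itself is the target. Thus it is optimal to learn $\gamma$, compress it,
and adjust with the compressed vector. This is not obvious, because the
memory could also be spent on the covariate imbalance $\sum_iA_iX_i$, to be
corrected later. The next lemma shows that $O(p)$ bits retain a vanishing
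fraction of a long sum. It is a Gaussian version of the coin problem bound
of \citet{bgw}.

\begin{lemma}[Running sums]\label{lem:sum}
Let $G_1,\ldots,G_L$ be independent $N(0,I_p)$ vectors, with $L\ge2$. Let
$S_0$ be fixed, and let each $S_i=F_i(S_{i-1},G_i)$ take at most $e^m$
values. Then
\[
\E\Big\|\E\Big[\sum_{i=1}^LG_i\,\Big|\,S_L\Big]\Big\|^2\le
\frac{8Lm}{\log L}.
\]
\end{lemma}

\section{Construction of a root-$n$ consistent and efficient estimator}
\label{sec:est}

The building block is an estimator of the inner product of two unknown
vectors. Divide the coordinates into $b=2^J\le q$ \emph{cells} of size at
most $\lceil q/b\rceil$. Regard the cells as the leaves of a binary tree,
so that level $\ell$ partitions the coordinates into $2^\ell$
\emph{blocks}. We will choose $b$ so that one cell fits in memory at full
precision. Vectors on a block are extended by zero.

\begin{definition}[Accessible vector]
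Let $x\in\R^q$ depend on $\P$ and on vectors already in memory, and let
$s\le t$. We say that $x$ is $(s,t)$-\emph{accessible from} $N_0\ge1$ if,
for every power of two $N\ge N_0$, each of the following can be done in one
pass over at most $N$ new observations:
\begin{enumerate}[(a)]
\item for a stored vector $y$, estimate $\ip xy$ without bias and with
variance at most $s^2\|y\|^2/N$;
\item for a given cell, estimate the restriction of $x$ to that cell
without bias and with covariance matrix at most $t^2I/N$.
\end{enumerate}
Means and variances are conditional on the past.
\end{definition}

For example, sample averages make $\E(AX)$ $(\kappa,\kappa)$-accessible.
In general $t$ will be much larger than $s$, and the aim is to keep $t$ out
of the leading term of the variance.

For a nonzero vector $y$ on a cell with $w$ coordinates and
$0<\delta\le1$, let $Q_\delta(y)$ round each coordinate toward zero to a
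multiple of the largest power of two not exceeding $\delta\|y\|/\sqrt w$.
Set $Q_\delta(0)=0$. Then
\begin{equation}\label{eq:quant}
\|y-Q_\delta(y)\|\le\delta\|y\|,\qquad \|Q_\delta(y)\|\le\|y\|.
\end{equation}
The multiples form an integer vector of norm at most $2\sqrt w/\delta$, so
$Q_\delta(y)$ takes $O(w\log(2/\delta))$ bits and one exponent to store.

Let $x$ and $x'$ be accessible. Fix $g=2^{\ell_0}\le b$ and a power of two
$N$, and put $N_\ell=gN/(8\cdot4^\ell)$. Start a running total at zero and
visit the $g$ blocks of level $\ell_0$ in turn. A visit to a block $B$ of
level $\ell$ creates two \emph{pilots} $h,h'$ on $B$. Write $H,H'$ for the
sums of the pilots of the ancestors of $B$, restricted to $B$; these are
zero at level $\ell_0$. Every estimate below uses new observations.
\begin{enumerate}[label=Step \arabic*,align=left,leftmargin=*]
\item For each cell of $B$ in turn, estimate $x$ on the cell from $N_J$
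observations and subtract $H$. If $\ell<J$, apply $Q_{1/8}$. The results
form $h$. Obtain $h'$ from $x'$ and $H'$ in the same way.
\item Estimate $\ip x{h'}$ and $\ip{x'}h$ from $N_\ell$ observations each.
Add both estimates to the total and subtract
$\ip H{h'}+\ip{H'}h+\ip h{h'}$.
\item If $\ell<J$, visit the two children of $B$. Then erase $h$ and $h'$.
\end{enumerate}

The pilots become more precise as the blocks become smaller. Only those
along one branch are in memory at any time, so both the memory and the
variance are geometric series.

\begin{lemma}[Inner products]\label{lem:ip}
Let $x$ and $x'$ be $(s,t)$- and $(s',t')$-accessible from $N_0\le N_J$.
The procedure reads at most $N$ observations. Its final total is unbiased
for $\ip x{x'}$, with variance at most
\[
\frac{10g\,(s^2\|x'\|^2+s'^2\|x\|^2)}{N}+\frac{12\,q\,t^2t'^2}{N_J^2}.
\]
Besides the memory of the routine being called, it holds $O(q/g)$ bits and
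$O(q/b+b/g)$ numbers.
\end{lemma}

The lemma can be applied to its own output. This is how we handle an
unknown design.

\begin{lemma}[Matrix--vector products]\label{lem:mv}
Let $1\le s\le t$ and $N_0\ge96qb^2t^4$. Let $T$ be symmetric with
$\|T\|\le a$, and let $\|x\|\le a'$. Suppose that $x$ is
$(a's,a't)$-accessible and that, for every stored $y$, the vector $Ty$ is
$(as\|y\|,at\|y\|)$-accessible, both from $N_0$. Then for every power of
two $g\le b$, the vector $Tx$ is
\[
\big(aa'\sqrt{21g}\,s,\ aa'\sqrt{21b}\,t\big)\text{-accessible from }
8b^2N_0,
\]
with the same additional memory as in Lemma~\ref{lem:ip}.
\end{lemma}

Write $W=I-\Sigma/\kappa$, so that $\Theta=\kappa^{-1}\sum_{k\ge0}W^k$.
Repeated halving of the exponent reaches $W^k$ after
$\lceil\log_2k\rceil$ nested uses of Lemma~\ref{lem:mv}. The resulting
variance factor grows subexponentially in $k$, whereas $\|W^k\|$ decays
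geometrically. Summing over $k$ gives a root-$n$ estimator of
$u^\top\Theta u'$. Applying the construction to the remainder in
\eqref{eq:dr} gives a nearly efficient one.

\begin{theorem}[Root-$n$ consistency and asymptotic linearity]
\label{thm:upper}
Let Assumption~\ref{ass:dim} hold. For every $c>0$ there are nonrandomized
one-pass estimators, using at most $cp$ bits for all large $n$, such that
\[
\Delta(c):=\limsup_{n\to\infty}\ \sup_{\P\in\cP}\
n\,\E(\hat\theta-\theta-\Pn\varphi)^2<\infty .
\]
Moreover, $\Delta(c)\le Ce^{-c/C}$ for $c\ge C$, where $C$ does not depend
on $c$.
\end{theorem}

If $M/p\to\infty$, we may let $c$ grow slowly with $n$. The estimator is
then asymptotically linear with influence function $\varphi$. Since
$\E\varphi^4$ is bounded on $\cP$, it follows that
$\sqrt{n/v(\P)}\,(\hat\theta-\theta)\rightsquigarrow N(0,1)$ whenever
$v(\P)$ stays away from zero.

When the design is known, Lemma~\ref{lem:ip} alone suffices, and it gives
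the order of the risk below the threshold as well.

\begin{prop}[Known design]\label{prop:iso}
Let Assumption~\ref{ass:dim} hold, with $M\ge\log^3n$ and
$n\ge p(1+p/M)\log^4n$. Then $\Risk_{n,M}(\cP^{\rm iso})\asymp1+p/M$.
\end{prop}

In this range Theorem~\ref{thm:lower}(b) gives
$\Risk_{n,M}(\cP)\ge c_0(p/M)^2$. Knowing the second moments of the
covariates therefore changes the rate when $M=o(p)$, although it does not
when memory is unlimited.

\section{Discussion}

One regression coefficient requires memory proportional to the number of
nuisance parameters, but any positive number of bits per parameter gives
the root-$n$ rate. The nuisance vector must be represented to some
accuracy, and for this rate the accuracy need not improve with the sample
size. Efficiency requires that it improve, but at no particular speed.

Our results have limitations. For an unknown design and $M=o(p)$ we do not
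determine the order of the risk, and we do not know whether
Theorem~\ref{thm:lower}(b) is sharp. The exact constant in
Theorem~\ref{thm:exact} is established only for the randomized model. We
treat a single pass and a bounded condition number. Finally, the constants
in Theorem~\ref{thm:upper} grow quickly with $\kappa$. The construction
shows what is attainable, and we have not studied it numerically.

\newpage
\appendix
\section*{Supplementary Material}

Our lower bounds are bounds on Bayes risks, so we may condition on the seed
and take the maps $F_i$ to be deterministic. We put $m=M\log2$ and use
three elementary facts.

\begin{enumerate}[(F1)]
\item If $G$ is a standard normal vector and $S$ is finitely valued, then
$\E\|\E[G\mid S]\|^2\le2\MI(G;S)$. Indeed, a distribution with mean $a$ has
Kullback--Leibler divergence at least $\|a\|^2/2$ from $N(0,I)$.

\item If $z$ is uniform on the unit sphere of $\R^d$, $\Gamma\succeq0$ and
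$k\ge1$, then $\|z^\top\Gamma z\|_{L_k}\le C(\tr\Gamma+k\|\Gamma\|)/d$. To
see this, integrate the bound
$\Pr(G^\top\Gamma G>2\tr\Gamma+3x\|\Gamma\|)\le e^{-x}$, which follows from
Lemma~1 of \citet{lm}. Then write $G=\|G\|z$ with independent factors and
use $\E\|G\|^{2k}\ge d^k$.

\item Cut a stream of independent inputs into consecutive segments. Let
$U_k$ be a centered square-integrable function of segment $k$, and let
$S_k^-$ and $S_k^+$ be the states before and after that segment. If $S$ is
the final state, then
\[
\E\Big\|\E\Big[\sum_kU_k\,\Big|\,S\Big]\Big\|^2
\le\sum_k\E\big\|\E[U_k\mid S_k^-,S_k^+]\big\|^2 .
\]
Indeed, specifying all the boundary states imposes one separate constraint
on each segment. Given these states, $U_k$ therefore has mean
$\E[U_k\mid S_k^-,S_k^+]$. These means are martingale differences, and
Jensen's inequality gives the claim.
\end{enumerate}

\section{Variance inflation (Theorem~\ref{thm:lower})}

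\begin{proof}
We let the estimator see a larger observation from which $Z$ can be
computed. Below, a \emph{pair} consists of two jointly Gaussian standard
normal vectors, and $0\le\psi\le1/2$.

For (a), let $z_1=1\in\R$ and let $z_2$ be uniform on the unit sphere of
$\R^p$. Given $z=(z_1,z_2)$, take independent pairs $O=(A,X')$ and
$(G_1,G_2)$ with cross-covariances $z_2^\top/2$ and $\psi z_1z_2^\top$.
Set $Y=G_1$ and $X=(X'+G_2)/\sqrt2$. Then $\E XX^\top=I$ and
$\theta=-2\psi/7$.

For (b), let $z_1,z_2$ be independent and uniform on the unit sphere of
$\R^{\lfloor p/2\rfloor}$. Given $z$, take independent pairs $(A,X_1')$,
$(Y,X_2')$ and $(G_1,G_2)$ with cross-covariances $z_1^\top/2$,
$z_2^\top/2$ and $\psi z_1z_2^\top$. Let $O$ consist of the first two
pairs. The covariates are $X_j=(X_j'+G_j)/\sqrt2$ for $j=1,2$, with one
more independent standard normal if $p$ is odd. The covariance matrix of
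$(A,z_1^\top X_1,z_2^\top X_2,Y)$ is tridiagonal, with unit diagonal and
off-diagonal entries $8^{-1/2},\psi/2,8^{-1/2}$. Hence
$\theta=\psi/(14-4\psi^2)$.

In both cases the eigenvalues of $\Sigma$ are within $2^{-1/2}$ of one, so
Assumption~\ref{ass:mom} holds. Also, $\theta$ does not depend on $z$,
vanishes at $\psi=0$, and satisfies $|\theta|\ge\psi/14$.

\emph{One step.} Fix a time $i$, a previous state $s$ and a value $o$ of
$O_i$. The next state is a function $S$ of $(G_1,G_2)$ with at most $2^M$
values. With expectations taken under independent $G_1$ and $G_2$, define
\[
V=\E[G_1G_2^\top\mid S],\qquad f_i(z,s,o)=\E(z_1^\top Vz_2)^2 .
\]
Let $a=1$ in case (a) and $a=2$ in case (b). We claim that, under the prior
on $z$,
\begin{equation}\label{eq:onestep}
\|f_i(\cdot,s,o)\|_{L_{2M}}\le C(M/p)^a .
\end{equation}
Let $\Gamma_{G_1}$ be the conditional second moment matrix of
$\E[G_2\mid G_1,S]$ given $G_1$. Then $0\preceq\Gamma_{G_1}\preceq I$, and
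$\tr\Gamma_{G_1}\le2m$ by (F1). For any unit vector $u$, the inequalities
of Jensen and Cauchy--Schwarz give
\[
\E(u^\top Vz_2)^2\le\E\{(u^\top G_1)^2\,z_2^\top\Gamma_{G_1}z_2\}
\le\sqrt3\,\{\E(z_2^\top\Gamma_{G_1}z_2)^2\}^{1/2}.
\]
Put $\Gamma(z_2)=\E[Vz_2z_2^\top V^\top]$. The right side bounds
$\|\Gamma(z_2)\|$, so Jensen's inequality and (F2) yield
\begin{equation}\label{eq:op}
\big\|\,\|\Gamma(z_2)\|\,\big\|_{L_{2M}}\le CM/p .
\end{equation}
In case (a) we have $f_i=\Gamma(z_2)$, and \eqref{eq:onestep} follows.

In case (b) we also need $\tr\Gamma(z_2)=z_2^\top\E[V^\top V]z_2$.
Conditioning on $G_2$ and using (F1) shows that $\E\|Vy\|^2\le2m$ for unit
$y$, that is, $\|\E V^\top V\|\le2m$. For any matrix $U$ of Frobenius norm
one, $\E\exp(G_1^\top UG_2/2)=\det(I-U^\top U/4)^{-1/2}\le2$. By Jensen's
inequality, the Frobenius norm of $V$ is at most $2\log(2/\omega)$ at a
value of $S$ that has probability $\omega$. The values with
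$\omega<2^{-M-x}$ have total probability at most $2^{-x}$. Thus
$\tr\E V^\top V\le CM^2$, and (F2) gives
$\|\tr\Gamma(z_2)\|_{L_{2M}}\le CM^2/p$. Now apply (F2) to
$f_i=z_1^\top\Gamma(z_2)z_1$ given $z_2$, and use \eqref{eq:op}. This
proves \eqref{eq:onestep}.

\emph{The whole stream.} The variables $S_{i-1}$ and $O_i$ depend on $z$.
The density of $O_i$ given $z$, relative to the standard normal
distribution, has $L_2$ norm at most $4/3$. Summing over the states and
using Cauchy--Schwarz gives, for every $\psi$,
\[
\E_\psi f_i(z,S_{i-1},O_i)\le\Big\{\sum_s\E f_i(z,s,O_i)^M\Big\}^{1/M}
\le\frac83\sup_{s,o}\|f_i(\cdot,s,o)\|_{L_{2M}}\le C(M/p)^a .
\]
By Mehler's formula, the likelihood ratio of $(G_1,G_2)$ under $\psi$
against $0$ equals $1+\psi(z_1^\top G_1)(z_2^\top G_2)$ plus a remainder
with second moment $\psi^4/(1-\psi^2)$. Given $(z,S_{i-1},O_i)$, the
$\chi^2$ divergence between the two distributions of $S_i$ is therefore at
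most $2\psi^2f_i+3\psi^4$. The distribution of $O_i$ given $z$ and the past
does not depend on $\psi$. By the chain rule and data processing, the
Kullback--Leibler divergence between the two marginal distributions of
$S_n$ is at most
\[
Cn\{\psi^2(M/p)^a+\psi^4\}.
\]
This is at most $1/2$ if $\psi^2$ is a small constant times
$\min\{(p/M)^a/n,\,n^{-1/2}\}$. The total variation distance is then at
most $1/2$, and Le Cam's two-point argument bounds the maximal mean squared
error below by $(\psi/14)^2/16$.
\end{proof}

\section{Running sums (Lemma~\ref{lem:sum})}

\begin{proof}
Call the left side $E$. Put $S_t=S_L$ for $t>L$. For $s\le\min(t,L)$ define
\[
\iota(s,t)=\MI(G_s;S_t\mid G_1,\ldots,G_{s-1}).
\]
The chain rule gives $\sum_s\iota(s,t)\le m$, and data processing shows
that $\iota(s,t)$ is nonincreasing in $t$.

Fix $h\in\{1,\ldots,L\}$. Let $I_k=(kh,(k+1)h]\cap[1,L]$ and
$U_k=\sum_{s\in I_k}G_s$. The past up to time $kh$ affects later states
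only through $S_{kh}$. Hence (F1) and the chain rule give
\[
\E\big\|\E[U_k\mid S_{kh},S_{(k+2)h}]\big\|^2
\le2h\sum_{s\in I_k}\iota(s,(k+2)h)\le2h\sum_{s\in I_k}\iota(s,s+h).
\]
Apply (F3) with the segments $(kh,(k+2)h]$, once for even $k$ and once for
odd $k$. Since $\|x+y\|^2\le2\|x\|^2+2\|y\|^2$, we obtain
$E\le4h\sum_{s=1}^L\iota(s,s+h)$. Dividing by $4h$ and summing over $h$
yields
\[
\frac{E\log L}4\le\sum_{t\le2L}\sum_s\iota(s,t)\le2Lm.\qedhere
\]
\end{proof}

\section{Efficiency bound (Theorem~\ref{thm:exact})}

\begin{proof}[Proof of the upper bound]
Fix $0<c'<c$. Divide the covariates into $b=\lceil\log^2n\rceil$ groups of
nearly equal size, and divide the first $n_0=\lfloor n/\log n\rfloor$
observations equally among the groups. For each group $B$ in turn, let
$\tilde\gamma_B$ be the average of $YX_B$. Then
$\E\|\tilde\gamma-\gamma\|^2=O(pb/n_0)=o(1)$.

For $w\ge9$, the unit ball of $\R^w$ is covered by at most
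$Cw^{5/2}2^{c'w}$ balls of radius $2^{-c'}$ \citep{rogers}. Before moving
to the next group, store $\|\tilde\gamma_B\|$ rounded up to a multiple of
$1/n$, together with the index of a ball containing the correspondingly
rescaled vector. This describes a vector $\hat\gamma$ with
$\|\hat\gamma_B-\tilde\gamma_B\|\le2^{-c'}(\|\tilde\gamma_B\|+1/n)$. Hence
$\E\|\hat\gamma-\gamma\|^2\le r^24^{-c'}+o(1)$.

Now average $A(Y-\hat\gamma^\top X)$ over the remaining observations. Given
$\hat\gamma$, this is unbiased for $\theta$ with variance
$(1+\|\hat\gamma-\gamma\|^2)/(n-n_0)$. Round all summands to multiples of
$n^{-2}$, keep each sum in $O(\log n)$ bits, and truncate the output to
$[-1,1]$. Rounding and overflow add $o(1/n)$ to the risk. The memory used
is $c'p+O((b+p/b)\log n)\le M$ for large $n$. Let $c'\uparrow c$.
\end{proof}

\begin{proof}[Proof of the lower bound]
Let $\gamma$ be uniform on the sphere of radius $r$, and independently let
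$\theta$ have density $\cos^2(\pi\theta/2)$ on $[-1,1]$. For fixed
$\gamma$, the Fisher information about $\theta$ in $S_n$ is
$\mathcal I(\theta,\gamma)=\E_{\theta,\gamma}
(\E_{\theta,\gamma}[\sum_iA_i\varepsilon_i\mid S_n])^2$. Apply the van
Trees inequality \citep{gill} for each $\gamma$, followed by Jensen's
inequality. The Bayes risk is at least
\begin{equation}\label{eq:vt}
\big\{\pi^2+\sup_\theta\E_\gamma\mathcal I(\theta,\gamma)\big\}^{-1}.
\end{equation}
Fix $\theta$ and cut the stream into segments of length
$L=\lceil\sqrt p\rceil$. Take one segment, relabel its observations
$1,\ldots,L$, and write $S_0,S_L$ for its boundary states, so that $S_0$
is now random. We will prove
\begin{equation}\label{eq:block}
\mathcal J:=\frac1L\E\Big(\E\Big[\sum_{i=1}^LA_i\varepsilon_i\,\Big|\,
\gamma,S_0,S_L\Big]\Big)^2\le\frac1{1+r^24^{-c}}+o(1),
\end{equation}
uniformly in $\theta$, the segment and the estimator. An incomplete last
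segment contributes at most $L=o(n)$, so (F3) and \eqref{eq:vt} then give
the theorem.

Fix $\tau>0$, $0<\delta<1/(2+8r^2)$ and $0<d<4^{-c}$.

\emph{Step 1: an approximation of $\gamma$.} Among all conditional
distributions of a vector $\mu$ given $(\gamma,S_0)$, choose one that comes
within $\delta$ of minimizing
\[
\Phi(\mu)=\E\|\gamma-\mu\|^2+\frac{\MI(\gamma;\mu\mid S_0)}{\tau p}.
\]
This small amount of side information plays the role of the pinning in
\citet{montanari}. Projecting on the ball of radius $r$ does not increase
$\Phi$, so we may assume $\|\mu\|\le r$. Draw $\mu$ independently of the
segment given $(\gamma,S_0)$, and put $w=\gamma-\mu$. Then $\|w\|\le2r$.
Comparison with $\mu=0$ gives $\MI(\gamma;\mu\mid S_0)\le(r^2+1)\tau p$.

A ball of radius $r\sqrt d$ meets the sphere within a cap of angle
$\arcsin\sqrt d$, which has measure at most $d^{(p-1)/2}$. If $\mu$ and
$\gamma$ were conditionally independent given $S_0$, summing over the
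states would bound the probability of $\|w\|^2\le r^2d$ by
\[
2^Md^{(p-1)/2}=e^{-(c_1+o(1))p},\qquad c_1=\tfrac12\log(4^{-c}/d)>0.
\]
Data processing for the indicator of this event therefore gives
\begin{equation}\label{eq:cap}
\Pr(\|w\|^2\le r^2d)\le\frac{\MI(\gamma;\mu\mid S_0)+\log2}{(c_1+o(1))p}
\le\frac{(r^2+1)\tau}{c_1}+o(1).
\end{equation}

\emph{Step 2: splitting the covariates.} Let $\lambda=1/(1+\|w\|^2)$, and
let $\alpha>0$ be the largest multiple of $\delta$ not exceeding
$\lambda-\delta$. Given $(\gamma,S_0,\mu)$, generate each observation of
the segment as follows. Take a centered Gaussian $(X_i',R_i)$ with
\[
\var(X_i')=(1-\alpha)I,\qquad\E X_i'R_i=w,\qquad\var(R_i)=1+\|w\|^2.
\]
This is possible because the implied conditional variance of $R_i$ given
$X_i'$ is $(1-\alpha/\lambda)/(1-\alpha)\ge\delta$. Independently take
$X_i''\sim N(0,\alpha I)$ and a uniform sign $A_i$, and set
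\[
X_i=X_i'+X_i'',\qquad Y_i=\theta A_i+\mu^\top X_i+R_i.
\]
These observations have the correct distribution. Moreover,
$\varepsilon_i=\varepsilon_i'-w^\top X_i''$, where
$\varepsilon_i'=R_i-w^\top X_i'$ has variance
$1-\alpha\|w\|^2\le\lambda+8r^2\delta$.

Let $D=(\alpha,(X_i',R_i,A_i)_{i\le L})$. The variable $\alpha$ takes at
most $1/\delta$ values. Comparing the conditional distribution of $R_i$
given $X_i'$ with $N(0,1)$ shows that
\begin{equation}\label{eq:D}
\MI(\gamma;D\mid S_0,\mu)\le\log(1/\delta)
+L\{2r^2+\tfrac12\log(1/\delta)\}=o(p).
\end{equation}
Given $(\gamma,S_0,\mu,D)$, the vectors $A_iX_i''/\sqrt\alpha$ are
independent and standard normal. They drive the states through maps that
depend on $(\mu,D)$ but not otherwise on $\gamma$. Consequently
\[
y=\E\Big[\sum_iA_iX_i''\,\Big|\,S_0,\mu,D,S_L\Big],\qquad
\Gamma=\frac1L\E[yy^\top\mid S_0,\mu,D]
\]
are unchanged by further conditioning on $\gamma$. We have
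$0\preceq\Gamma\preceq I$, and Lemma~\ref{lem:sum} gives
$\tr\Gamma\le8m/\log L=o(p)$.

Add $(\mu,D)$ to the conditioning in $\mathcal J$, which can only increase
it. The inner expectation becomes $\sum_iA_i\varepsilon_i'-w^\top y$. The
two terms are orthogonal, because the first is a function of
$(\gamma,S_0,\mu,D)$ and the second is centered given these variables.
Thus
\begin{equation}\label{eq:J}
\mathcal J\le\E\lambda+8r^2\delta+\E\,w^\top\Gamma w .
\end{equation}

\emph{Step 3: the last term is small.} Let $\Pi$ project on the
eigenvectors of $\Gamma$ with eigenvalue above $\delta$. Its rank is at
most $k=8m/(\delta\log L)=o(p)$, and
$w^\top\Gamma w\le4r^2\delta+\|\Pi w\|^2$. The ball of radius $2r$ in the
range of $\Pi$ has a $\delta$-net with at most $(1+4r/\delta)^k$ points,
determined by $(S_0,\mu,D)$. Let $\mu'$ be $\mu$ plus the net point nearest
to $\Pi w$. Then
\[
\|\gamma-\mu'\|^2\le\|w\|^2-\|\Pi w\|^2+\delta^2 .
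\]
By the chain rule and \eqref{eq:D},
\[
\MI(\gamma;\mu'\mid S_0)-\MI(\gamma;\mu\mid S_0)
\le\MI(\gamma;D\mid S_0,\mu)+k\log(1+4r/\delta)=o(p).
\]
Since $\Phi(\mu')\ge\Phi(\mu)-\delta$, it follows that
$\E\|\Pi w\|^2\le\delta+\delta^2+o(1)$. Substituting this and
\eqref{eq:cap} in \eqref{eq:J} gives
\[
\mathcal J\le\frac1{1+r^2d}+\frac{(r^2+1)\tau}{c_1}+(12r^2+2)\delta+o(1).
\]
Let $n\to\infty$, then $\delta,\tau\downarrow0$, and finally
$d\uparrow4^{-c}$. This proves \eqref{eq:block}.
\end{proof}

\section{Inner products and matrix--vector products
(Lemmas~\ref{lem:ip} and~\ref{lem:mv})}

\begin{proof}[Proof of Lemma~\ref{lem:ip}]
Steps 1 and 2 at level $\ell$ read
$2\cdot2^{J-\ell}N_J+2N_\ell\le4N_\ell$ observations, and
$\sum_{\ell\ge\ell_0}2^\ell\cdot4N_\ell\le N$. The blocks along one branch
contain at most $2b/g$ cells in total. Their rounded pilots take $O(q/g)$
bits and $O(b/g)$ exponents. Only $O(1)$ unrounded cell vectors are held at
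a time. This proves the memory bound.

On a block, write $e=x-H$ and $e'=x'-H'$, and let $\omega,\omega'$ be the
estimation errors in Step 1. Step 2 estimates the first three terms on the
right of
\[
\ip e{e'}=\ip e{h'}+\ip h{e'}-\ip h{h'}+\ip{e-h}{e'-h'}.
\]
For $\ell<J$ the last term is the sum of $\ip e{e'}$ over the two children.
For $\ell=J$ it is $\ip\omega{\omega'}$. The error of the total is
therefore the sum of all the errors made in Step 2, minus the sum of
$\ip\omega{\omega'}$ over the leaves. In the order in which they are
generated, these terms are martingale differences. Hence the total is
unbiased and their variances add.

Let $E_\ell$ be the expected sum of $\|e\|^2$ over level $\ell$, and let
$\nu=qt^2/N_J$, which bounds the corresponding sum of $\|\omega\|^2$. We
have $E_{\ell_0}=\|x\|^2$. By \eqref{eq:quant},
$\|e-h\|^2\le\|e+\omega\|^2/32+2\|\omega\|^2$, so
$E_{\ell+1}\le(E_\ell+\nu)/32+2\nu$. It follows that
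$E_\ell\le32^{\ell_0-\ell}\|x\|^2+3\nu$. The expected sum of $\|h\|^2$ over
level $\ell$ is at most $E_\ell+\nu$. Since
$N_\ell=4^{\ell_0-\ell}N/(8g)$, the estimates of $\ip{x'}h$ contribute at
most
\[
\sum_{\ell=\ell_0}^J\frac{s'^2(32^{\ell_0-\ell}\|x\|^2+4\nu)}{N_\ell}
\le\frac{10g\,s'^2\|x\|^2}N+\frac{16}3\,\frac{qt^2t'^2}{N_J^2}
\]
to the variance. The estimates of $\ip x{h'}$ satisfy the symmetric bound,
and the leaves contribute at most $qt^2t'^2/N_J^2$. Adding the three bounds
proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mv}]
Let $N\ge8b^2N_0$, so that $N_J\ge N/(8b^2)\ge N_0$. For routine (a), apply
Lemma~\ref{lem:ip} to $\ip{Tx}y=\ip x{Ty}$. The variance is at most
\[
a^2a'^2\|y\|^2\Big(\frac{20gs^2}N+\frac{768\,qb^4t^4}{N^2}\Big)
\le\frac{21g\,s^2a^2a'^2\|y\|^2}N .
\]
For routine (b), let $N'=N/(2b)$. For each cell $B$ in turn, obtain an
estimate $y_B$ of $x$ on $B$ from $N'$ observations. Then estimate $Ty_B$
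on the requested cell from $N'$ more, add the result to a running total,
and erase $y_B$. The errors of the $2b$ calls are martingale differences,
so the total is unbiased. The calls of the first kind contribute covariance
at most $a^2a'^2t^2I/N'$. Those of the second kind contribute at most
\[
\frac{a^2t^2}{N'}\sum_B\E\|y_B\|^2\,I\preceq
\frac{a^2a'^2t^2}{N'}\Big(1+\frac{qt^2}{N'}\Big)I.
\]
As $qt^2\le N'$, the sum is at most $6b\,a^2a'^2t^2I/N$.
\end{proof}

\section{Asymptotic linearity and known design
(Theorem~\ref{thm:upper} and Proposition~\ref{prop:iso})}

We first arrange for all arithmetic to be exact. Replace $Z$ by zero if
$\|Z\|>n$, an event of probability at most $\kappa^4q^4/n^8=O(n^{-4})$.
Otherwise round its coordinates toward zero to multiples of
$2^{-\lceil3\log_2n\rceil}$. Uniformly over $\cP$, this changes $\Sigma$
and $\theta$ by $O(n^{-2})$. It changes $u^\top Z$ by $o(1)$ in $L_4$ for
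unit $u$, and hence changes $\varphi$ by $o(1)$ in $L_2$. We may therefore
work with the rounded data. For large $n$ they satisfy
Assumption~\ref{ass:mom} with a larger constant, which we take to be a
power of two and again call $\kappa$.

All routines average over a power of two of observations, so all stored
numbers are dyadic rationals. Multiplication by a sample average of
$ZZ^\top$ lengthens a number by $O(\log n)$ bits, and $Q_\delta$ does not
lengthen it. The schedule of calls is fixed in advance and is part of the
maps $F_i$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{Step 1: powers of $W$.} We have $\|W\|\le\rho:=1-\kappa^{-2}$. Choose
$K=O(\log n)$ so that $\Theta_K=\kappa^{-1}\sum_{k<K}W^k$ satisfies
$\|\Theta-\Theta_K\|\le n^{-2}$. Let $b\asymp\log^3n$ be a power of two.
Fix a constant $g\ge1$, and let $g_j$ be the smallest power of two that is
at least $gj^2$. Define
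\[
s_0=t_0=2,\qquad s_j^2=21g_js_{j-1}^2,\qquad t_j^2=21b\,t_{j-1}^2 .
\]
We claim that for $j\le\lceil\log_2K\rceil$, $0\le k\le2^j$, and every
stored $y$, the vector $W^ky$ is
$(\rho^ks_j\|y\|,\rho^kt_j\|y\|)$-accessible from $(8b^2)^jn^{1-\eta/2}$.

For $j=0$ use sample averages, noting that
$\E(u^\top Z)^2(y^\top Z)^2\le\kappa^2\|u\|^2\|y\|^2$ and $2\rho\ge1$. For
the induction step write $k=k_1+k_2$ with $k_1,k_2\le2^{j-1}$, and apply
Lemma~\ref{lem:mv} with $T=W^{k_1}$, $x=W^{k_2}y$ and $g_j$. Its conditions
hold for large $n$. Indeed, $j=O(\log\log n)$ implies that $g_j\le b$ and
that $t_j$ and $(8b^2)^j$ are $n^{o(1)}$, while $q=O(n^{1-\eta})$.

A call at level $j$ passes to the next level vectors that have undergone at
most $2^j$ further multiplications by sample averages. Along any chain of
nested calls there are thus $O(K)$ such multiplications, and every number
has $O(\log^2n)$ bits. At most one call per level is active, and its input
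vectors are read where they are stored. The total memory is
\[
\sum_j\big\{O(q/g_j)+O((q/b+b)\log^2n)\big\}=O(q/g)+o(q).
\]

\emph{Step 2: root-$n$ consistency.} Treat the terms of $\Theta_Ky$ one
after another. The term $k=0$ is known. Give term $k\ge1$ a power of two of
observations between $N/(4k^2)$ and $N/(2k^2)$. Then $\Theta_Ky$ is
$(s\|y\|,t\|y\|)$-accessible from $n^{1-\eta/2+o(1)}$, with $t=n^{o(1)}$
and
\[
s^2\le4\sum_{k\ge1}k^2\rho^{2k}s^2_{\lceil\log_2k\rceil}.
\]
This series converges because $s_j^2\le4(42g)^j(j!)^2$. Routine (a)
therefore estimates $\Theta_{AY}$ and $\Theta_{YY}$ with mean squared error
$O(1/n)$.

Let $f:\R^2\to\R$ have bounded first and second derivatives and satisfy
$f(x_1,x_2)=-x_1/x_2$ in a neighborhood of
$[-\kappa,\kappa]\times[1/\kappa,\kappa]$. Then
$\hat\theta=f(\hat\Theta_{AY},\hat\Theta_{YY})$ has mean squared error
$O(1/n)$. For $g$ large enough the memory is at most $cp$. Since $v(\P)$ is
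bounded on $\cP$, this proves $\Delta(c)<\infty$.

\emph{Step 3: near efficiency.} Now take $g=1$ and fix $0<\delta\le1$. The
constants below do not depend on $\delta$. Let $e_A,e_Y$ be the coordinate
vectors of $A$ and $Y$. For $u\in\{e_A,e_Y\}$, use the first
$\lfloor n/\log n\rfloor$ observations to estimate $\Theta_Ku$ cell by
cell, applying $Q_\delta$ to each cell as it is completed. Call the result
$x_u$, and replace it by zero if $\|x_u\|>2\kappa$. The replacement does
not increase the distance to $\Theta u$. The two vectors take
$O(p\log(2/\delta))$ bits, and
\begin{equation}\label{eq:pilot}
\E\|x_u-\Theta u\|^2\le C\delta^2+o(1).
\end{equation}

Condition on them. The residuals $r_u=u-\Sigma x_u$ have bounded norm, and
sample averages make them $(C,C)$-accessible. By Step 2 and
Lemma~\ref{lem:mv}, $\Theta_Kr_{e_Y}$ is $(C,n^{o(1)})$-accessible from
$n^{1-\eta/2+o(1)}$. Lemma~\ref{lem:ip}, with $N\asymp n$, then estimates
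$\ip{r_u}{\Theta_Kr_{e_Y}}$ from the remaining observations, using $O(p)$
bits. The estimate is unbiased, with variance at most
\[
C(\|r_u\|^2+\|r_{e_Y}\|^2)/n+o(1/n).
\]
In parallel, sum $(x_u^\top Z)(x_{e_Y}^\top Z)$ over all the remaining
observations. Substitute both estimates in \eqref{eq:dr} to obtain
$\hat\Theta_{AY}$ and $\hat\Theta_{YY}$. By \eqref{eq:pilot} and
Assumption~\ref{ass:mom}, the error in estimating $u^\top\Theta e_Y$ is
$\Lambda_u+\zeta_u$, where
\[
\Lambda_u=-(\Pn-\P)\{(u^\top\Theta Z)(e_Y^\top\Theta Z)\},\qquad
n\,\E\zeta_u^2\le C\delta^2+o(1).
\]
Here we used that leaving out $o(n)$ observations changes a centered
average by $o(n^{-1/2})$ in $L_2$. The eighth moment bound gives
$\E\Lambda_u^4=O(n^{-2})$. With $f$ as in Step 2,
\[
\hat\theta-\theta=-\frac{\Lambda_{e_A}+\theta\Lambda_{e_Y}}{\Theta_{YY}}
+O\Big(\sum_u(\Lambda_u^2+|\zeta_u|)\Big).
\]

It remains to identify the leading term. We have
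$e_Y^\top\Theta Z=\Theta_{YY}\varepsilon$. The variable
$(e_A+\theta e_Y)^\top\Theta Z$ does not involve $Y$, is orthogonal to $X$,
and has inner product one with $A$, so it equals $\xi/\E\xi^2$. The leading
term is therefore $\Pn\varphi$. This proves $\Delta(c)\le C\delta^2$
whenever $c\ge C\log(2/\delta)$, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
The assumptions imply $p/M\le\sqrt n$, so Theorem~\ref{thm:lower}(a) gives
the lower bound $c_0p/M$. Inequality \eqref{eq:vt} with $r=1$ and
$\mathcal I\le n$ gives a constant lower bound.

For the upper bound, put $x=\E(AX)$ and $x'=\E(YX)$. On $\cP^{\rm iso}$,
\[
\theta=\frac{\E(AY)-\ip x{x'}}{\E A^2-\ip xx},
\]
and the denominator is at least $1/\kappa$. Rounding the data changes the
numerator and denominator by $O(n^{-2})$. Both vectors have bounded norm
and are $(C,C)$-accessible from $N_0=1$, using numbers of $O(\log n)$ bits.
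Apply Lemma~\ref{lem:ip} with $g\asymp1+p/M$, $b\asymp g\log n$ and
$N\asymp n$. The memory is $O(p/g+\log^2n)$, which is at most $M$ if the
constant in $g$ is large enough. Each inner product is estimated with
variance
\[
O\big(g/n+pg^2\log^4n/n^2\big)=O(g/n).
\]
Estimate the two moments by sample averages, truncate the numerator and
denominator to their known ranges, and take the ratio.
\end{proof}

\section{Memory thresholds (Theorem~\ref{thm:main})}

\begin{proof}
If $\liminf M/p>0$, Theorem~\ref{thm:upper} gives $\Risk_{n,M}(\cP)=O(1)$.
If $M/p\to0$ along a subsequence, Theorem~\ref{thm:lower} shows that
$\Risk_{n,M}(\cP)\to\infty$ along it. This proves (i).

If $M/p\to\infty$, apply Theorem~\ref{thm:upper} with $c=c_n\to\infty$
sufficiently slowly. Then
$\sup_{\P}n\,\E(\hat\theta-\theta-\Pn\varphi)^2\to0$. Since
$n\,\E(\Pn\varphi)^2=v(\P)$ is bounded, the estimators are efficient.
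Conversely, suppose that $M\le cp$ along a subsequence, for some finite
$c>0$. On $\cP^{\rm rand}_1\subset\cP$ we have $v(\P)=1$. The minimax risk
is nonincreasing in $M$, so Theorem~\ref{thm:exact} bounds the maximal
scaled risk there below by $1+4^{-c}-o(1)$. No sequence of estimators is
then efficient. This proves (ii).
\end{proof}

\end{document}
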